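\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Online box packing is exponentially hard in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In online $d$-dimensional box packing, axis-parallel boxes arrive one at a time, and each must be placed, without rotation, into a unit cube. Since 1993 the best known asymptotic competitive ratios have grown as $1.691\ldots^d$, while the known lower bounds for general algorithms did not even tend to infinity with $d$. We show that exponential growth is unavoidable: every online algorithm, deterministic or randomized, has an asymptotic competitive ratio of at least $(3/2)^{d-1}$. This bound is tight up to a constant factor for boxes whose first $d-1$ sides are at least $1/4$. We also show that the harmonic constant $1.691\ldots$ is not the correct base of the exponent, by giving a deterministic algorithm for arbitrary boxes with an asymptotic competitive ratio of $O(1.66^d)$. The lower bound hides a vanishing fraction of slightly oversized items in the input. An offline solution sets them aside at almost no cost, but an online algorithm recognizes them only after it has packed them.
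\end{abstract}

\section{Introduction}\label{intro}

Box packing, also called $d$-dimensional geometric bin packing, is one of the two classical multidimensional versions of bin packing \cite{CR89,CV93,ES05,CKPT17}. An item is a box with side lengths $s_1,\ldots,s_d\in(0,1]$, and a bin is a copy of $[0,1]^d$. Every item has to receive a bin and a position in it, so that its $i$th side is parallel to the $i$th axis and the items of a bin have disjoint interiors. The goal is to use few bins. An online algorithm must fix the bin and the position of an item before it sees the next item.

For an input $L$, let $ALG(L)$ be the number of bins used by the algorithm $ALG$, and let $OPT(L)$ be the smallest number of bins that can hold $L$. The asymptotic competitive ratio of $ALG$ is
$$\lim_{N\to\infty}\ \sup_{OPT(L)\ge N}\frac{ALG(L)}{OPT(L)}\ .$$
For a randomized algorithm, $ALG(L)$ is replaced by its expectation, and $L$ does not depend on the random choices of the algorithm. The dimension is fixed in this definition, so additive terms that depend only on $d$ are ignored. All competitive ratios in this paper are asymptotic.

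The first online algorithms for box packing are due to Coppersmith and Raghavan \cite{CR89}. Csirik and van Vliet \cite{CV93} obtained ratios arbitrarily close to $\Pi_\infty^d$, where $\Pi_\infty\approx1.69103$ is the limiting ratio of the Harmonic algorithms of Lee and Lee \cite{LL85}. They also showed that algorithms of {\em bounded space}, which keep only a constant number of bins open, cannot do better. Epstein and van Stee \cite{ES05} matched this bound with bounded space algorithms. Han et al.\ \cite{HCTZZ11} obtained the ratios $2.5545$ for $d=2$ and $4.3198$ for $d=3$, but the base of the exponent has remained $\Pi_\infty$. The same base appears in the offline approximation ratio $\Pi_\infty^{d-1}$ of Caprara \cite{Cap08}.

Much less was known about lower bounds for unrestricted algorithms. For $d=2$, a sequence of improvements led to the bound $1.91$ of Epstein \cite{Eps19}. For $d=3$, van Vliet \cite{Vliet95} proved a bound of $2.043$, and a bound of $2.111$ is attributed to an unpublished manuscript \cite{BVW96}. See \cite{Stee15,BHSVW,CKPT17} for the history. To the best of our knowledge, no lower bound tending to infinity with $d$ was known, so it was possible that one constant bounds the competitive ratio in all dimensions. In contrast, for vector packing, which is the other classical version, the ratio is known to be linear in $d$ up to polylogarithmic factors \cite{BEL20,BC20}.

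In this paper we show that the best possible competitive ratio for box packing is $2^{\Theta(d)}$. Our main result is a lower bound of $(3/2)^{d-1}$. It holds for randomized algorithms with unlimited space and running time, and it also holds for $d$-dimensional strip packing. Our second result is a deterministic algorithm of competitive ratio $O(1.66^d)$. Thus, unbounded space improves the ratio by an exponential factor. The algorithm runs in polynomial time for fixed $d$, so for large $d$ it also improves on the offline bound of \cite{Cap08}. Table \ref{tab} summarizes the bounds. We do not determine the exact base for arbitrary boxes, but we show that it is $3/2$ if the first $d-1$ sides of every box are at least $1/4$.

\begin{table}[b!]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{||l||c||c||}
\hline\hline
 & previous bound & new bound\\
\hline
lower bound, $d=3$ & $2.043$ \cite{Vliet95},\ \ $2.111$ \cite{BVW96} & $2.25$\\
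\hline
lower bound, $d\to\infty$ & a constant & $(3/2)^{d-1}$\\
\hline
upper bound, $d\to\infty$ & $O(1.69104^d)$ \cite{CV93} & $O(1.66^d)$\\
\hline\hline
\end{tabular}
\caption{\label{tab} Bounds on the asymptotic competitive ratio of $d$-dimensional box packing.}
\end{table}

The earlier lower bounds for boxes present lists of identical items and stop after an unknown list. Our starting point is instead the adaptive method that Balogh, B\'ek\'esi, D\'osa, Epstein and Levin \cite{BBDEL} developed for bin packing with cardinality constraints, following \cite{Blitz,BCKK04,FK13}, and later applied to square packing \cite{BBDELv}. There, sizes are generated by a binary search, so that an item is classified as small or large only after it has been packed. We run one such search in each of $d-1$ coordinates, and we drive all of them by the same biased coin. A binary search driven by hidden bits was used for advice complexity by Boyar et al.\ \cite{BKLL16}. A loss of $3/2$ caused by enlarging items that fit together tightly appears in the study of offline rounding algorithms by Bansal and Khan \cite{BK14}.

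The main step is to make a very small number of enlarged items cause this loss in $d-1$ coordinates at once. For this we use the last coordinate. The items are thin plates, and the plates of each phase are much thicker than those of the previous phase. An efficient packing has to stack many plates of one phase close together, and such a stack almost always contains an oversized plate. The oversized plate prevents the thicker plates of later phases from fitting tightly next to the stack.

\paragraph{Paper outline.} Section \ref{prem} fixes notation and reduces lower bounds to the analysis of random inputs. Section \ref{stru} constructs these inputs, and Section \ref{mainres} derives the lower bound from them. The algorithm is given in Section \ref{upper}.

\section{Preliminaries}\label{prem}

Throughout the paper, $d\ge2$ and $n=d-1$. The last side of an item is its {\em height}. A packed item is identified with its interior, which is a product of $d$ open subintervals of $(0,1)$. The product of the first $n$ intervals is its {\em base}, and the last one is its {\em vertical interval}. If the bases of two items of one bin intersect, then their vertical intervals are disjoint.

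We use three elementary facts about open subintervals of $(0,1)$. An interval longer than $\frac12$ contains the point $\frac12$. An interval longer than $\frac13$ contains $\frac13$ or $\frac23$. Two intervals whose total length exceeds $1$ intersect.

The next lemma is the form of Yao's principle \cite{Yao77} that we need.

\begin{lemma}\label{yao}
Let $\alpha,\beta>0$ and $C\ge0$. Suppose that for every positive integer $N$ there is a random input $L_N$, taking finitely many values, such that $OPT(L_N)\ge N$ always holds, $\E[OPT(L_N)]\le\beta N+C$, and every deterministic online algorithm uses at least $\alpha N$ bins for $L_N$ in expectation. Then every randomized online algorithm has a competitive ratio of at least $\alpha/\beta$.
\end{lemma}

\begin{proof}
Consider a randomized algorithm whose competitive ratio is smaller than a number $R$. If $N$ is large enough, its expected cost on every value of $L_N$ is at most $R$ times the optimal cost. Its expected cost on $L_N$ is therefore at most $R(\beta N+C)$. Conditioning on the random choices of the algorithm shows that this expected cost is at least $\alpha N$. Letting $N\to\infty$ gives $R\ge\alpha/\beta$.
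\end{proof}

\section{Construction of the input}\label{stru}

Fix an integer $K\ge3$, a positive integer $N$, and a rational number $0<\eta\le\frac1{15}$. We define a random input $L_N$ that does not depend on the algorithm.

\subsection{Phases and heights}

Let $m=2^n$, and let $S_1,\ldots,S_m$ be all the subsets of $\{1,\ldots,n\}$, in any order. The input has $m$ phases. Phase $j$ consists of $N/t_j$ items of height
$$t_j=K^{-3(m+1-j)}\ .$$
Thus $1/t_j$ is an integer, $t_{j+1}=K^3t_j$ for $j<m$, and the total height of each phase is $N$. An item of phase $j$ is called {\em narrow} in the coordinates of $S_j$, and {\em wide} in the coordinates of $\{1,\ldots,n\}\setminus S_j$. Narrow sides will be close to $\frac25$, and wide sides will be close to $\frac35$. The items of all phases are numbered $1,\ldots,T$ in their order of arrival.

\subsection{The sides of the bases}

For every coordinate $1\le i\le n$ we define thresholds $x^i_1,\ldots,x^i_{T+1}$, starting with $x^i_1=\frac25$. For $r=1,\ldots,T$, the following steps are applied.

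\begin{enumerate}
\item Item $r$ is presented. Its $i$th side is $x^i_r$ if it is narrow in coordinate $i$, and $1-x^i_r$ if it is wide in coordinate $i$.
\item Independently of all earlier choices, item $r$ is declared {\em oversized} with probability $1/K$, and {\em regular} otherwise.
\item For every $i$, let $x^i_{r+1}=x^i_r+\sigma^i_r\cdot\eta\,3^{-r}$. Here $\sigma^i_r=1$ if item $r$ is regular and narrow in coordinate $i$, or oversized and wide in coordinate $i$. In the other two cases, $\sigma^i_r=-1$.
\end{enumerate}

The sizes of items $1,\ldots,r$ depend only on the declarations for items $1,\ldots,r-1$. They are therefore independent of the event that item $r$ is oversized. Every threshold differs from $\frac25$ by less than $\frac\eta2\le\frac1{30}$, so narrow sides lie in $(\frac13,\frac12)$ and wide sides lie in $(\frac12,\frac23)$. We denote the final thresholds by $\theta_i=x^i_{T+1}$.

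\begin{lemma}\label{sizes}
The following properties hold in every coordinate $1\le i\le n$.
\begin{enumerate}
\item[(a)] The $i$th side of a regular item is smaller than $\theta_i$ if it is narrow, and smaller than $1-\theta_i$ if it is wide.
\item[(b)] Let $r<r'$ be two items, exactly one of which is narrow in coordinate $i$. If $r$ is oversized, then the sum of their $i$th sides exceeds $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\sum_{q>r}3^{-q}<3^{-r}$, the difference $x^i_{r'}-x^i_r$ is non-zero and has the sign $\sigma^i_r$ whenever $r<r'\le T+1$. Taking $r'=T+1$ gives (a). For (b), if $r$ is narrow, then $x^i_{r'}<x^i_r$, and the sum is $x^i_r+1-x^i_{r'}>1$. If $r$ is wide, then $x^i_{r'}>x^i_r$, and the sum is $1-x^i_r+x^i_{r'}>1$.
\end{proof}

\begin{corollary}\label{opt}
We always have $OPT(L_N)\ge N$, and $\E[OPT(L_N)]\le(1+\frac mK)N+m$.
\end{corollary}

\begin{proof}
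In any packing, the bases of all items of the phase with $S_j=\emptyset$ contain the point $(\frac12,\ldots,\frac12)$. Their total height is $N$, so they require $N$ bins.

For the upper bound, take $N$ bins and cut each of them at $\theta_i$ in every coordinate $i\le n$. This divides a bin into $m$ boxes of height $1$. Give phase $j$ the box that uses $[0,\theta_i]$ for $i\in S_j$ and $[\theta_i,1]$ for $i\notin S_j$. By Lemma \ref{sizes}(a), any $1/t_j$ regular items of phase $j$ can be stacked in this box. Hence the $N$ bins hold all the regular items.

The oversized items of phase $j$ are stacked in additional bins, $1/t_j$ items per bin. Their expected number is $N/(Kt_j)$, so the expected number of these bins is at most $N/K+1$ for each phase.
\end{proof}

\section{A lower bound of $\boldsymbol{(3/2)^{d-1}}$}\label{mainres}

Fix a deterministic online algorithm, and let the random variable $A$ be the number of bins that it uses for $L_N$. We make no assumption on the structure of its packing. Give every item of phase $j$ the weight $t_j2^{-|S_j|}$. The total weight of the input is
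\begin{equation}\label{total}
N\sum_{j=1}^m2^{-|S_j|}=N\left(\frac32\right)^n .
\end{equation}
We will show that, apart from items of small expected total weight, a bin of the algorithm holds a weight of little more than $1$.

Consider a packed item of phase $j$. For every $i\in S_j$, let $\lambda_i=\frac13$ if the interval of the item in coordinate $i$ contains $\frac13$, and let $\lambda_i=\frac23$ otherwise. In both cases the interval contains $\lambda_i$. We call $(\lambda_i)_{i\in S_j}$ the {\em label} of the item.

A {\em column} is a pair $(B,q)$, where $B$ is a bin and $q\in\{\frac13,\frac23\}^n$. An item of phase $j$ {\em belongs} to this column if it is packed into $B$ and its label satisfies $\lambda_i=q_i$ for all $i\in S_j$. There is no condition on the wide coordinates, so the base of the item need not contain the point $q$. A bin has $2^n$ columns, and an item of phase $j$ belongs to exactly $2^{n-|S_j|}$ columns.

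\begin{lemma}\label{conflict}
Let $r<r'$ be two items that belong to a common column. If they are of the same phase, or if $r$ is oversized, then their vertical intervals are disjoint.
\end{lemma}

\begin{proof}
It suffices to show that their intervals intersect in every coordinate $i\le n$. Let $(B,q)$ be the common column. If both items are narrow in coordinate $i$, both intervals contain $q_i$. If both are wide, both intervals contain $\frac12$. If exactly one is narrow, the items are of different phases. Then $r$ is oversized, and the total length of the two intervals exceeds $1$ by Lemma \ref{sizes}(b).
\end{proof}

Next, we extend the effect of an oversized item to the items packed near it. Let $\ell_j=K^2t_j$. Then $1/\ell_j$ is an integer, and
\begin{equation}\label{scales}
\ell_j\le\frac{t_{j'}}K\qquad\mbox{for all } j'>j\ .
\end{equation}
Partition $[0,1)$ into $1/\ell_j$ half-open intervals of length $\ell_j$, called the {\em windows} of phase $j$. Two items of phase $j$ are in the same {\em group} if they are packed into the same bin, they have the same label, and the lower endpoints of their vertical intervals lie in the same window. Items of one group belong to the same columns. A bin contains at most $2^{|S_j|}/\ell_j$ groups of phase $j$.

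An item is called {\em covered} if its group contains an oversized item that arrived before it, and it is called {\em exposed} otherwise.

\begin{lemma}\label{exposed}
The expected total weight of the exposed items is at most $\frac mK\cdot\E[A]$.
\end{lemma}

\begin{proof}
Let $Y_j$ be the number of exposed items of phase $j$, and let $Z_j$ be the number of those that are also oversized. The packing of items $1,\ldots,r$ is determined by the declarations for items $1,\ldots,r-1$. Hence these declarations also determine whether item $r$ is exposed, and this event is independent of the event that item $r$ is oversized. Summing over the items of phase $j$ gives $\E[Z_j]=\E[Y_j]/K$.

Among the oversized items of a group, only the first one is exposed. Therefore $Z_j\le A\cdot2^{|S_j|}/\ell_j$ always holds. The expected weight of the exposed items of phase $j$ is thus
$$t_j2^{-|S_j|}\cdot K\cdot\E[Z_j]\le\frac{Kt_j}{\ell_j}\cdot\E[A]=\frac{\E[A]}K\ .$$
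The claim follows by summing over the $m$ phases.
\end{proof}

\begin{lemma}\label{covered}
The total weight of the covered items of any bin is at most $\frac K{K-2}$.
\end{lemma}

\begin{proof}
For an item $u$ of phase $j$ with the vertical interval $(z_u,z_u+t_j)$, define the {\em core} of $u$ to be
$$\left(z_u+\frac{t_j}K\ ,\ z_u+t_j-\frac{t_j}K\right).$$
We claim that two distinct covered items $u,v$ of one column have disjoint cores. If they are of the same phase, this follows from Lemma \ref{conflict}.

Otherwise, let $u$ be of phase $j$ and let $v$ be of phase $j'>j$. The group of $u$ contains an oversized item $b$. This item belongs to the same column and arrives before $v$, so the vertical intervals of $b$ and $v$ are disjoint by Lemma \ref{conflict}. Suppose that a point $y$ lies in the cores of both $u$ and $v$, and let $y'=y+z_b-z_u$. The items $b$ and $u$ have equal heights, so $y'$ lies in the vertical interval of $b$. On the other hand, $|y'-y|<\ell_j\le t_{j'}/K$ by the definition of a group and by (\ref{scales}). As $y$ is in the core of $v$, the point $y'$ lies in the vertical interval of $v$ too. This contradiction proves the claim.

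The length of a core is $1-\frac2K$ times the height of its item. Hence the covered items of a column have a total height of at most $\frac K{K-2}$. Take the average of this bound over the $2^n$ columns of a bin. A covered item of phase $j$ contributes $t_j2^{n-|S_j|}/2^n$ to the average, which is exactly its weight.
\end{proof}

Every item is covered or exposed. By (\ref{total}) and Lemmas \ref{exposed} and \ref{covered},
\begin{equation}\label{cost}
N\left(\frac32\right)^n\le\left(\frac K{K-2}+\frac mK\right)\E[A]\ .
\end{equation}
By Corollary \ref{opt} and Lemma \ref{yao}, the competitive ratio of every randomized online algorithm is therefore at least
$$\frac{(3/2)^n}{\left(\frac K{K-2}+\frac mK\right)\left(1+\frac mK\right)}\ .$$
This holds for every $K\ge3$, and $m=2^{d-1}$ does not depend on $K$. Letting $K\to\infty$, we obtain our main result.

\begin{theorem}\label{main}
For every $d\ge2$, every deterministic or randomized online algorithm for $d$-dimensional box packing has an asymptotic competitive ratio of at least $(3/2)^{d-1}$. This holds even if the first $d-1$ sides of every item lie in $(\frac13,\frac23)$.
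\end{theorem}

In $d$-dimensional strip packing, the items are packed into $[0,1]^{d-1}\times[0,\infty)$, and the cost is the largest height reached by an item.

\begin{corollary}
Every deterministic or randomized online algorithm for $d$-dimensional strip packing has an asymptotic competitive ratio of at least $(3/2)^{d-1}$.
\end{corollary}

\begin{proof}
All heights in $L_N$ are at most $K^{-3}$. Cut the strip into layers of height $1-K^{-3}$, and use one bin for the items whose lower faces lie in a given layer. This turns an online strip packing of height $H$ into an online packing with at most $H/(1-K^{-3})+1$ bins. Thus (\ref{cost}) holds with this quantity in place of $A$. The optimal height for $L_N$ lies between $N$ and $OPT(L_N)$. The proof of Lemma \ref{yao} now gives the claim, letting first $N\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{remark}
The number of items, their heights and their phases are not random, and $\eta$ can be arbitrarily small. Hence Theorem \ref{main} remains true for algorithms that are given the entire input in advance, up to any fixed positive error in the side lengths.
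\end{remark}

\section{An upper bound below the harmonic bound}\label{upper}

This section is devoted to the following theorem.

\begin{theorem}\label{alg}
For every $d\ge2$, there is a deterministic online algorithm for $d$-dimensional box packing whose asymptotic competitive ratio is at most $27d\cdot1.657^d=O(1.66^d)$.
\end{theorem}

We did not optimize the constants, and the bound is smaller than $\Pi_\infty^d$ only for large $d$ ($d\ge500$ suffices). In one dimension, Harmonic is improved by reserving bins in which an item slightly larger than $\frac12$ joins an item slightly larger than $\frac13$ \cite{LL85}. We make such a reservation independently in every coordinate. This creates cells of $3^d$ shapes in fixed proportions, and the choice of a shape for each item becomes a load balancing problem. Solving that problem online costs a factor that is only logarithmic in the number of shapes.

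We write $O_d(1)$ for a quantity that is bounded by a function of $d$.

\subsection{Packing into cells of one shape}

The following lemma is essentially known \cite{CV93,ES05}. We include a proof, which uses the halving technique of \cite{ES05}.

\begin{lemma}\label{harm}
There is an online algorithm that packs every list of items into at most
$$3\sum_u\ \prod_{i=1}^d\frac1{\lfloor1/s_i(u)\rfloor}+O_d(1)$$
bins, where $s_i(u)$ is the $i$th side of the item $u$.
\end{lemma}

\begin{proof}
For a side $s$, let $k=\lfloor1/s\rfloor$, let $e\ge0$ be the smallest integer with $k<2d\cdot2^e$, and let $a=\lfloor k/2^e\rfloor$. Then $1\le a<2d$. If $e=0$, then $a=k$, and otherwise $a\ge d$. In both cases $a2^e\le k\le(1+\frac1d)a2^e$. Round $s$ up to $1/(a2^e)$. As $(1+\frac1d)^d<3$, the volume of a rounded item is at most $3\prod_i1/\lfloor1/s_i\rfloor$.

Items with different vectors $(a_1,\ldots,a_d)$ use different bins, so fix one of these fewer than $(2d)^d$ vectors. Its bins are cut into blocks with sides $1/a_1,\ldots,1/a_d$, and a new bin is opened only when an unused block is needed and none is left. For a vector $f$ of non-negative integers, a {\em piece of type $f$} is a box with sides $1/(a_i2^{f_i})$. We maintain a set of free pieces, at most one of each type.

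A rounded item requires a piece of some type $e=(e_1,\ldots,e_d)$. Among the free pieces whose type satisfies $f\le e$ in every component, take one that maximizes $\sum_if_i$. If there is none, take an unused block, which has type $0$. As long as the type of the current piece is not $e$, halve it in a coordinate where its type is smaller than $e$, declare one half free, and continue with the other half. The item is placed into the final piece. The new free pieces have distinct types, all of which are at most $e$ and have a larger sum than the type initially taken. By the choice of that type, no free pieces of these types existed, and the invariant is kept.

The free pieces have a total volume of at most $\sum_f2^{-(f_1+\cdots+f_d)}=2^d$, and the unused blocks have a total volume of at most $1$. All other space is occupied by rounded items, which proves the bound.
\end{proof}

\subsection{The algorithm}

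Let $\mathcal C=\{1,\frac58,\frac38\}$, and define
$$\mu(1)=1.507\ ,\qquad\mu(\tfrac58)=\mu(\tfrac38)=0.15\ .$$
A {\em shape} is a vector $c\in\mathcal C^d$, and we let $\mu(c)=\prod_i\mu(c_i)$. A {\em cell} of shape $c$ is a box with sides $c_1,\ldots,c_d$.

Bins are opened in {\em bundles}. A bundle consists of $1657^d$ bins, indexed by the vectors $b\in\{1,\ldots,1657\}^d$. Bin $b$ is cut at $\frac58$ in each coordinate $i$ with $b_i\le150$, and it is not cut in the other coordinates. A bundle thus has exactly $1000^d\mu(c)$ cells of each shape $c$.

For an item $u$ and a shape $c$, let
$$k(u,c)=\prod_{i=1}^d\left\lfloor\frac{c_i}{s_i(u)}\right\rfloor .$$
The shape $c$ is {\em admissible} for $u$ if $k(u,c)\ge1$, and then we let $p(u,c)=1/(\mu(c)k(u,c))$. The shape $(1,\ldots,1)$ is always admissible, and $p(u,c)\le P$ for $P=(20/3)^d$. The {\em load} $X_c$ of a shape $c$ is the sum of $p(u,c)$ over the items assigned to it so far.

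The algorithm assigns a new item to an admissible shape for which the increase in $\sum_cX_c^d$ is smallest. The items assigned to $c$ are packed into cells of shape $c$ by the algorithm of Lemma \ref{harm}, with the coordinates scaled so that a cell becomes a unit cube. A new bundle is opened when a new cell of some shape is needed and none is available.

By Lemma \ref{harm}, at most $3\mu(c)X_c+O_d(1)$ cells of shape $c$ are used. The number of bundles is therefore at most $3\max_cX_c/1000^d+O_d(1)$, and
\begin{equation}\label{bins}
ALG(L)\le3\cdot1.657^d\cdot\max_cX_c+O_d(1)\ .
\end{equation}

\subsection{A fractional assignment with small loads}

We show that the items of any input can be divided fractionally among the shapes so that no load exceeds the optimal cost. Define $w:(0,1]\to(0,1]$ by
$$w(s)=\begin{cases}
\frac{17}{20}&\mbox{if } s\in(\frac12,\frac58],\\[2pt]
\frac{37}{80}&\mbox{if } s\in(\frac13,\frac38],\\[2pt]
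1/\lfloor1/s\rfloor&\mbox{otherwise.}
\end{cases}$$
If $q$ is a positive integer and $s\le\frac1q$, then $k=\lfloor1/s\rfloor$ satisfies $k\ge q$ and $s>\frac1{k+1}$. Hence
\begin{equation}\label{density}
w(s)\le\frac1{\lfloor1/s\rfloor}\le\frac{q+1}q\cdot s\qquad\mbox{for } s\le\frac1q\ .
\end{equation}

\begin{lemma}\label{knap}
If $s_1\ge s_2\ge\cdots$ are finitely many positive numbers whose sum is at most $1$, then $\sum_jw(s_j)\le1.507$.
\end{lemma}

\begin{proof}
The claim is clear for a single number. If $s_1\le\frac12$, the sum is at most $\frac32$ by (\ref{density}). The table lists all other cases. In each row, the last summand bounds the weight of the numbers in the third column, by (\ref{density}) with the stated value of $q$.
$$\renewcommand{\arraystretch}{1.35}
\begin{array}{|c|c|c|c|l|}
\hline
s_1&s_2&\mbox{remaining numbers}&q&\mbox{bound on }\sum_jw(s_j)\\
\hline
(\frac58,1]&(\frac13,\frac38)&\sum_{j\ge3}s_j<\frac1{24}&24&1+\frac{37}{80}+\frac{25}{576}<1.506\\
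(\frac58,1]&(0,\frac13]&\sum_{j\ge2}s_j<\frac38&3&1+\frac12=1.5\\
(\frac12,\frac58]&(\frac38,\frac12)&\sum_{j\ge3}s_j<\frac18&8&\frac{17}{20}+\frac12+\frac9{64}<1.491\\
(\frac12,\frac58]&(\frac13,\frac38]&\sum_{j\ge3}s_j<\frac16&6&\frac{17}{20}+\frac{37}{80}+\frac7{36}<1.507\\
(\frac12,\frac58]&(\frac14,\frac13]&\sum_{j\ge3}s_j<\frac14&4&\frac{17}{20}+\frac13+\frac5{16}<1.496\\
(\frac12,\frac58]&(0,\frac14]&\sum_{j\ge2}s_j<\frac12&4&\frac{17}{20}+\frac58=1.475\\
\hline
\end{array}$$
No bound in the last column exceeds $1.507$.
\end{proof}

The next lemma is the standard duality between packing and piercing intervals. We use it in the way that dual feasible functions are used in \cite{FS04,Cap08}.

\begin{lemma}\label{measure}
Let $\mathcal I$ be a finite family of open subintervals of $(0,1)$ with non-negative weights. Suppose that every subfamily of pairwise disjoint intervals has a total weight of at most $W$. Then there is a measure $\nu$ on $(0,1)$ of total mass $W$ such that $\nu(I)$ is at least the weight of $I$, for every $I\in\mathcal I$.
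\end{lemma}

\begin{proof}
Let $0=y_0<\cdots<y_g=1$ be points that include all the endpoints. Let $F(y)$ be the largest total weight of pairwise disjoint members of $\mathcal I$ contained in $(0,y)$. Place a mass of $F(y_h)-F(y_{h-1})\ge0$ at the midpoint of $(y_{h-1},y_h)$, for $1\le h\le g$. An interval $I=(a,b)\in\mathcal I$ receives the mass $F(b)-F(a)$. This is at least its weight, because $I$ can be added to any disjoint subfamily contained in $(0,a)$. The total mass is $F(1)\le W$, and the missing mass is placed arbitrarily.
\end{proof}

\begin{lemma}\label{frac}
For every input $L$ there are numbers $y(u,c)\ge0$, defined for the items $u$ and their admissible shapes $c$, such that
$$\sum_cy(u,c)\ge1\quad\mbox{for every } u,\qquad\sum_uy(u,c)\,p(u,c)\le OPT(L)\quad\mbox{for every } c\ .$$
\end{lemma}

\begin{proof}
Fix an optimal packing, in which item $u$ occupies the open box $Q(u)=\prod_iI_i(u)$ of its bin. Let $\mathcal I$ consist of all the intervals $I_i(u)$, where an interval of length $s$ has the weight $w(s)$.

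We define a measure $\nu_a$ of total mass $\mu(a)$ for every $a\in\mathcal C$. The measure $\nu_1$ is obtained from Lemma \ref{measure} with $W=1.507$, which is allowed by Lemma \ref{knap}. The measure $\nu_{5/8}$ has the mass $\frac3{20}$ at the point $\frac12$. The measure $\nu_{3/8}$ has the mass $\frac3{40}$ at each of the points $\frac13$ and $\frac23$. Every $I\in\mathcal I$ of length $s$ satisfies
\begin{equation}\label{cover}
\sum_{a\in\mathcal C}\left\lfloor\frac as\right\rfloor\nu_a(I)\ge1\ .
\end{equation}
Indeed, if $s\in(\frac12,\frac58]$, the terms $a=1$ and $a=\frac58$ contribute at least $\frac{17}{20}+\frac3{20}$. If $s\in(\frac13,\frac38]$, the terms $a=1$ and $a=\frac38$ contribute at least $2\cdot\frac{37}{80}+\frac3{40}$. For any other $s$, the term $a=1$ alone contributes at least $1$.

For a shape $c$, let $\nu_c$ be the product of the measures $\nu_{c_1},\ldots,\nu_{c_d}$. Its total mass is $\mu(c)$. Define $y(u,c)=k(u,c)\,\nu_c(Q(u))$. This expression vanishes for inadmissible shapes, so (\ref{cover}) gives
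$$\sum_cy(u,c)=\prod_{i=1}^d\ \sum_{a\in\mathcal C}\left\lfloor\frac a{s_i(u)}\right\rfloor\nu_a(I_i(u))\ge1\ .$$
For an admissible shape, $y(u,c)\,p(u,c)=\nu_c(Q(u))/\mu(c)$. The boxes $Q(u)$ of one bin are disjoint, so these quantities sum to at most $1$ in each bin of the optimal packing.
\end{proof}

\subsection{The competitive ratio}

It remains to compare the loads of the algorithm with those of the fractional assignment. This is the greedy analysis of Awerbuch et al.\ \cite{AAGKKV} for load balancing in $\ell_p$ norms (see also \cite{AAFPW}), applied with $p=d$.

\begin{lemma}\label{greedy}
The final loads satisfy $\max_cX_c\le9d\cdot OPT(L)+3dP$.
\end{lemma}

\begin{proof}
Let $X_c$ denote the final loads, and let $\Lambda=(\sum_cX_c^d)^{1/d}$. When item $u$ arrives, assigning it to an admissible shape $c$ would increase the sum of the $d$th powers of the loads by at most $d\cdot p(u,c)(X_c+P)^{d-1}$. The algorithm chooses the smallest increase, and $\sum_cy(u,c)\ge1$. The actual increase is therefore at most
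$$d\sum_cy(u,c)\,p(u,c)\,(X_c+P)^{d-1}\ .$$
We sum over the items and apply Lemma \ref{frac}. Then we apply H\"older's inequality and the triangle inequality, recalling that there are $3^d$ shapes. This gives
\begin{align*}
\Lambda^d&\le d\cdot OPT(L)\sum_c(X_c+P)^{d-1}\\
&\le3d\cdot OPT(L)\Big(\sum_c(X_c+P)^d\Big)^{(d-1)/d}\ \le\ 3d\cdot OPT(L)\,(\Lambda+3P)^{d-1}\ .
\end{align*}
If $\Lambda\ge3dP$, then $(\Lambda+3P)^{d-1}\le(1+\frac1d)^{d-1}\Lambda^{d-1}\le3\Lambda^{d-1}$, and so $\Lambda\le9d\cdot OPT(L)$. Otherwise $\Lambda<3dP$. The claim follows since $\max_cX_c\le\Lambda$.
\end{proof}

By (\ref{bins}) and Lemma \ref{greedy}, $ALG(L)\le27d\cdot1.657^d\cdot OPT(L)+O_d(1)$, which proves Theorem \ref{alg}.

The same tools show that the lower bound has the correct order of growth for a class of inputs that contains those of Section \ref{stru}.

\begin{corollary}\label{tight}
For boxes whose first $d-1$ sides are at least $\frac14$, and whose heights are arbitrary, the best possible asymptotic competitive ratio is $\Theta((3/2)^d)$, both for deterministic and for randomized algorithms.
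\end{corollary}

\begin{proof}
The lower bound is Theorem \ref{main}. For the upper bound we use the algorithm of Lemma \ref{harm} directly. Let $h(s)=1/\lfloor1/s\rfloor$. If numbers that are at least $\frac14$ sum to at most $1$, then their $h$-values sum to at most $\frac32$. This follows from (\ref{density}) if none of them exceeds $\frac12$. Otherwise there is at most one other number, and its $h$-value is at most $\frac12$. For arbitrary positive numbers of sum at most $1$, the $h$-values sum to at most $2$, again by (\ref{density}).

Apply Lemma \ref{measure} with the weights $h$ to the intervals of an optimal packing, separately in each coordinate. The product of the resulting measures has the total mass $2(3/2)^{d-1}$, and it gives every item $u$ a mass of at least $\prod_ih(s_i(u))$. Hence $\sum_u\prod_ih(s_i(u))\le2(3/2)^{d-1}OPT(L)$, and the competitive ratio is at most $6(3/2)^{d-1}$.
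\end{proof}

\section{Conclusion}

The best possible competitive ratio for online box packing lies between $(3/2)^{d-1}$ and $O(1.66^d)$, with or without randomization. The exact base of the exponent remains open. By Corollary \ref{tight}, a lower bound with a base above $3/2$ would require sides shorter than $\frac14$ in more than one coordinate. Our bounds do not improve the known ones for $d=2$. The lower bound relies on fixed orientations and on very thin items, so it applies neither to packing with rotations nor to packing hypercubes.

\end{document}
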